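\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rank}}
\newenvironment{proof}{\par\noindent{\it Proof:} }{\hfill$\Box$\par\medskip}

\newtheorem{prop}{Proposition}[section]
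\newtheorem{lem}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{ass}[prop]{Assumption}

\title{The Patterson Conjecture for Convex Cocompact\\ and Anosov Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $G=KAN$ be an Iwasawa decomposition of a connected semisimple Lie group
of real rank one with finite center. Let $M$ be the centralizer of $A$ in $K$
and $P=MAN$, so that $G/P$ is the boundary of $X=G/K$. We identify the Lie
algebra of $A$ with $\R$, write $a^s=e^{s\log a}$, and define $\rho$ by
$a^{2\rho}=\det\Ad(a)_{|\mathfrak n}$. Let $\Gamma\subset G$ be an infinite
convex cocompact subgroup with limit set $\Lambda\subset G/P$. It may be
cocompact and it may have torsion. We fix finite dimensional representations
$\sigma$ of $M$ and $\varphi$ of $\Gamma$, where $\varphi$ need not be unitary.

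An element $g\in\Gamma$ of infinite order is conjugate in $G$ to some
$m_ga_g\in MA^+$. Let $n(g)$ be the index of $\langle g\rangle$ in the
centralizer of $g$ in $\Gamma$. The Selberg zeta function is given for large
$\Ree s$ by
\begin{equation}\label{zeta1}
Z(s)=\exp\Big(-\sum_{[g]}\frac1{n(g)}\,
\frac{a_g^{-s-\rho}\,\tr\sigma(m_g)\,\tr\varphi(g)}
{\det(1-\Ad(m_ga_g)^{-1}_{|\mathfrak n})}\Big),
\end{equation}
where $[g]$ runs over the conjugacy classes of infinite order. For
torsion-free $\Gamma$ this is the usual Euler product
$$\prod_{[g],\,n(g)=1}\ \prod_{j\ge0}\det\Big(1-a_g^{-s-\rho}\,
S^j(\Ad(m_ga_g)^{-1}_{|\mathfrak n})\otimes\sigma(m_g)\otimes\varphi(g)\Big).$$

Fix $\lambda\in\C$, put $\ve=s-\lambda$, and let $\cO$ be the ring of
convergent power series in $\ve$. For $k\ge1$ let $man\in P$ act on
$V_\sigma\otimes(\ve^{-k}\cO/\cO)$ by $\sigma(m)a^{\rho-\lambda-\ve}$. We
tensor the associated homogeneous bundle over $G/P$ with $\varphi$. Its
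distribution and hyperfunction sections with support in $\Lambda$ form
$\Gamma$-modules $W^k_{-\infty}\subset W^k_{-\omega}$. We set
$W^+_{*}=\bigcup_kW^k_*$ for $*=-\infty,-\omega$. Thus $W^1_*$ is the part of
the twisted principal series $H^{\sigma,\lambda}_*\otimes\varphi$ carried by
the limit set, and $W^k_*$ is a $k$-fold extension of it by itself. For a
$\Gamma$-module $W$ with finite dimensional cohomology put
$$\chi(\Gamma,W)=\sum_p(-1)^p\dim H^p(\Gamma,W),\qquad
\chi_1(\Gamma,W)=\sum_p(-1)^pp\dim H^p(\Gamma,W).$$

Patterson \cite{Pa} conjectured that $H^*(\Gamma,W^1_{-\infty})$ is finite
dimensional, that $\chi$ vanishes, and that $-\chi_1$ is the order of $Z$ at
$\lambda$. Bunke and Olbrich \cite{BO95} proved the hyperfunction version for
torsion-free cocompact groups, using $k=2$ at $\lambda=0$. They later
replaced hyperfunctions by distributions in that case \cite{BO97,BO98}.
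Cocompact lattices of higher rank were treated by Deitmar \cite{De}. In
infinite covolume the best result known to us is \cite{BO99}. It gives the
formula for large $k$ if $G=SO(1,n)_0$, $\Gamma$ is torsion-free, $\sigma$ and
$\varphi$ are trivial, and the coefficients are hyperfunctions. Its proof
depends on the spectral description of the divisor of $Z$ by Patterson and
Perry \cite{PP}. Olbrich \cite{Ol} computed $H^*(\Gamma,W^+_{-\omega})$ for
many other $\sigma$. He left open its relation to $Z$, and also the comparison
of hyperfunctions with distributions in positive degrees. The following
theorem answers both questions without any of these restrictions.

\begin{theorem}\label{main}
Let $*=-\infty$ or $*=-\omega$.
\begin{enumerate}
\item For $k=1,2,\dots$ and for $k=+$ the inclusion induces an isomorphism
$$H^*(\Gamma,W^k_{-\infty})\cong H^*(\Gamma,W^k_{-\omega}),$$
and these spaces are finite dimensional.
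\item $\chi(\Gamma,W^k_*)=0$ for $k=1,2,\dots$.
\item Let $k(\lambda)$ be the least $k\ge1$ such that $\ve^k$ annihilates
$H^*(\Gamma,W^+_*)$. Then
$$\ord_{s=\lambda}Z(s)=\chi(\Gamma,W^+_*)=-\chi_1(\Gamma,W^k_*)
\qquad\mbox{for all }k\ge k(\lambda).$$
\end{enumerate}
\end{theorem}

Patterson's formula therefore holds as it stands whenever $k(\lambda)=1$. One
might hope that some fixed $k$ always works, as $k=2$ does in \cite{BO95}. Our
second theorem shows that this fails already in the simplest situation.

\begin{theorem}\label{sharp}
Let $G=PSL(2,\R)$ and let $\sigma$ and $\varphi$ be trivial. For every
$m\ge1$ there are a Schottky group $\Gamma\subset G$ and $\lambda\in\C$ such
that $\ord_{s=\lambda}Z(s)\ge m$ and
$$-\chi_1(\Gamma,W^k_*)=\min\{k,\ \ord_{s=\lambda}Z(s)\}
\qquad\mbox{for all }k\ge1.$$
\end{theorem}

So the literal conjecture is false for Fuchsian Schottky groups, and the
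bound $k\ge k(\lambda)$ in Theorem \ref{main} cannot be improved in general.

The proof of Theorem \ref{main} uses no spectral theory on
$\Gamma\backslash X$. It needs only that $\Gamma$ is word hyperbolic and
expands near $\Lambda$. We prove it in that generality (Theorem
\ref{general}), which includes {\it all Anosov subgroups of semisimple groups
of arbitrary rank}. On the Rips complex of $\Gamma$ we construct a chain map
$T$ which pushes simplices towards a variable point of $\Lambda$ and is
homotopic to the identity (Lemma \ref{T}). On chains with coefficients in jets
along $\Lambda$ it acts as a transfer operator of small essential spectral
radius. This reduces the cohomology to a finite complex of $\cO$-modules
(Proposition \ref{finite}). The same operator shows that germs which are flat
along $\Lambda$ have no homology, and this gives the comparison with
hyperfunctions (Proposition \ref{hyper}). Finally, a computation along the
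axis of each element of $\Gamma$ (Proposition \ref{local}) identifies $Z'/Z$
with the trace of an operator built from $T$.

Several ingredients have predecessors. The contraction of the Rips complex
is due to Rips, and the approximation of transfer operators by Taylor
polynomials goes back to Ruelle \cite{Ru}. Reductions of a complex to finitely
many resonant states appear for flows in \cite{DR,GGHW}. For surfaces, transfer
operators and group cohomology are related in \cite{BLZ}. We obtain the
meromorphic continuation of $Z$ along the way, but do not claim it as new;
see \cite{Fr,DG} and, for Anosov groups, \cite{DMS,GLW}. The degeneration of
Schottky groups used for Theorem \ref{sharp} is that of \cite{We,LMPT}.

Theorem \ref{main} turns the computations of \cite{Ol} into formulas for the
divisor of $Z$. For example, let $G$ be linear, $X$ different from the Cayley
plane, $\Gamma$ torsion-free and not cocompact, $\varphi$ trivial, and
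$(\sigma,\lambda)$ not ``very special'' in the sense of \cite{Ol}. By
\cite[Thm.~1.3]{Ol} the cohomology of $W^+_{-\omega}$ then lives in degree
zero. It is the space $E^+_\Lambda(\sigma_\lambda)$ generated by the boundary
values of the polar parts of Eisenstein series. Hence
$\ord_{s=\lambda}Z(s)=\dim E^+_\Lambda(\sigma_\lambda)$.

We do not treat groups with cusps, and for them Theorem \ref{main} is false.
For $\Gamma=PSL(2,\mathbb Z)$ and $\Ree s>\rho$ the sum of the translates of
the delta distribution at the cusp is a non-zero holomorphic family of
invariants. Its Taylor expansions make $H^0(\Gamma,W^+_{-\infty})$ infinite
dimensional.

\section{Resolutions for expanding actions}

\subsection{The general setting}\label{setting}

Let $\Gamma$ be an infinite word hyperbolic group with word metric $\dist$,
word length $|x|$ and $\delta$-thin triangles. We use the standard facts of
\cite[III.H, III.$\Gamma$]{BH}. Suppose that $\Gamma$ acts by analytic
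diffeomorphisms on a compact real analytic Riemannian manifold $F$, and that
its Gromov boundary is identified with a subset $\Lambda\subset F$ by an
equivariant homeomorphism. Let $V\to F$ be an equivariant analytic complex
vector bundle. Let $b:\Gamma\times F\to\R$ be analytic in the second variable
with $b(gg',\xi)=b(g,g'\xi)+b(g',\xi)$. We put $B(x,\xi)=b(x,x^{-1}\xi)$, so
that
\begin{equation}\label{cocycle}
B(gx,g\xi)=B(x,\xi)+b(g,\xi).
\end{equation}

\begin{ass}\label{ass}
There are $c,C>0$ such that, whenever $x$ lies on a geodesic ray from the
identity $e$ to $\xi\in\Lambda$,
$$\|D_{x^{-1}\xi}\,x\|\le Ce^{-c|x|},\qquad B(x,\xi)\ge c|x|-C.$$
\end{ass}

By equivariance and the chain rule, if $y$ is within distance $R$ of a ray
from $x$ to $\xi$, then
\begin{equation}\label{expand}
\begin{split}
\|D_{y^{-1}\xi}(x^{-1}y)\|&\le C(R)\,e^{-c\dist(x,y)},\\
B(y,\xi)-B(x,\xi)&\ge c\dist(x,y)-C(R).
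\end{split}
\end{equation}
For all $x,y$ we have $|B(y,\xi)-B(x,\xi)|=O(\dist(x,y))$.

An element $g$ of infinite order has exactly two fixed points $g_\pm$ in
$\Lambda$. Its positive powers stay near a ray to $g_+$. By (\ref{expand})
the eigenvalues of $D_{g_+}g$ have modulus less than one, those of $D_{g_-}g$
have modulus greater than one, and $\ell(g):=b(g,g_+)>0$. The index $n(g)$ is
finite. We define
\begin{equation}\label{zeta2}
\begin{split}
w_s(g)&=e^{-s\ell(g)}\,\frac{\tr(g|V_{g_+})\,|\det D_{g_+}g|}{\det(1-D_{g_+}g)},\\
Z(s)&=\exp\Big(-\sum_{[g]}\frac{w_s(g)}{n(g)}\Big).
\end{split}
\end{equation}

Suppose that $g$ is shortest in its conjugacy class and $|g|>8\delta$. The
$\langle g\rangle$-translates of a geodesic from $e$ to $g$ form a path
$(z_i)_{i\in\mathbb Z}$ with $z_0=e$ and $z_{i+|g|}=gz_i$, which we call the
{\it axis} of $g$. Each subpath of length $|g|$ spells a conjugate of $g$ and
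is therefore geodesic. By \cite[III.H.1.13]{BH} the axis is an embedded
quasi-geodesic with constants independent of $g$, and $z_i\to g_+$ as
$i\to\infty$. So $\|D_{g_+}g\|=O(e^{-c|g|})$ and $\ell(g)\ge c|g|-O(1)$. It
follows that the series in (\ref{zeta2}) converges absolutely for large
$\Ree s$.

Let $V^k$ be the bundle $V\otimes(\ve^{-k}\cO/\cO)$, with the action of $g$ on
the fibre over $\xi$ multiplied by $e^{-(\lambda+\ve)b(g,\xi)}$. As before,
$W^k_{-\infty}$ and $W^k_{-\omega}$ are its distribution and hyperfunction
sections supported in $\Lambda$, and $W^+_*$ is their union over $k$.

\begin{theorem}\label{general}
Under Assumption \ref{ass} the function $Z$ continues meromorphically to
$\C$. For each $\lambda$ the inclusions $W^k_{-\infty}\subset W^k_{-\omega}$
induce isomorphisms in cohomology, and there is a finite family of positive
integers $m_{p,j}$, $p\ge0$, such that
\begin{align}
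H^p(\Gamma,W^+_*)&\cong\bigoplus_j\cO/\ve^{m_{p,j}}\cO,\label{plus}\\
\dim H^p(\Gamma,W^k_*)&=\sum_j\min\{k,m_{p,j}\}+\sum_j\min\{k,m_{p-1,j}\},
\label{dimk}\\
\ord_{s=\lambda}Z(s)&=\sum_{p,j}(-1)^pm_{p,j}.\label{order}
\end{align}
\end{theorem}

Formula (\ref{dimk}) gives $\chi(\Gamma,W^k_*)=0$ and
$-\chi_1(\Gamma,W^k_*)=\sum(-1)^p\min\{k,m_{p,j}\}$. So all assertions of
Theorem \ref{main} hold under Assumption \ref{ass}. There are two main
examples.

\medskip\noindent{\it Convex cocompact groups.} Let $F=G/P$. Let $V$ be the
bundle induced by $man\mapsto\sigma(m)a^\rho$, tensored with $\varphi$. For
$u\in K$ let $b(g,uP)$ be the logarithm of the Iwasawa $A$-component of $gu$.
The orbit map $\Gamma\to X$ is a quasi-isometric embedding and identifies the
Gromov boundary with the limit set. If $x$ lies on a ray from $e$ to
$\xi=uP$, the Morse lemma gives $x=uau'$ with $a\in\overline{A^+}$,
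$\log a\ge c|x|-C$, and $u'$ in a fixed compact subset of $G$. The derivative
of $a$ at $eP$ is $\Ad(a)$ on the negative root spaces, and $b(a,eP)=\log a$.
This proves Assumption \ref{ass}. The modules $W^k_*$ are those of the
introduction, and (\ref{zeta2}) becomes (\ref{zeta1}). Hence Theorem
\ref{general} implies Theorem \ref{main}.

\medskip\noindent{\it Anosov groups.} Let $G$ have any rank, let $P$ be a
parabolic subgroup, and let $\Gamma$ be $P$-Anosov. Take $F=G/P$ with a
$K$-invariant metric. The boundary embedding and the first inequality of
Assumption \ref{ass} are part of the definition of the Anosov property in
\cite{KLP}. The second inequality follows from the first if
$b(g,\xi)=-\log|\det D_\xi g|$. For $V$ we may take any homogeneous bundle
tensored with any $\varphi$. So Theorem \ref{general} covers every
representation induced from a finite dimensional representation of $P$.

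\subsection{The Rips resolution}

Fix an integer $d$ which is large compared with $\delta$. The simplices of
the Rips complex are the non-empty subsets of $\Gamma$ of diameter at most
$d$. The proof of its contractibility \cite[III.$\Gamma$.3.23]{BH} repeatedly
moves a vertex farthest from a base point along a geodesic towards that point.
It therefore proves the following statement.
\begin{itemize}
\item[(R)] The vertices of a union of geodesics issuing from one point span a
contractible subcomplex.
\end{itemize}
Let $(\cC,\partial)$ be the complex of oriented chains with coefficients in
$\C$. Since stabilizers are finite, it is a finite resolution of the trivial
module by finitely generated projective $\C\Gamma$-modules.

Let $S$ be the set of ordered simplices $\alpha=(x_0,\dots,x_p)$. We write
$|\alpha|=p$, $x(\alpha)=x_0$ and
$\dist(\alpha,\beta)=\dist(x(\alpha),x(\beta))$. Let $B(\alpha,\xi)$ be the
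mean of the $B(x_i,\xi)$. The group $\Gamma$ acts freely on $S$, and the
finite set $S_0=\{\alpha\,|\,x(\alpha)=e\}$ represents the orbits. We regard
$\cC$ as the alternating part of $\C[S]$ and extend every operator $Q$ on $\cC$
by zero on the kernel of the antisymmetrization. The coefficient of $\alpha$ in
$Q\beta$ is denoted by $Q(\alpha,\beta)$. All commutators are graded.

For a $\Gamma$-module $W$ let $\cC(W)$ be the space of alternating families
$(u_\alpha)_{\alpha\in S}$ in $W$ with $u_{g\alpha}=gu_\alpha$. It is a direct
summand of $W^{S_0}$ and is isomorphic to $\cC\otimes_\Gamma W$. Thus it
computes $H_*(\Gamma,W)$, and the functor $W\mapsto\cC(W)$ is exact. If $W$ is
locally convex and $\Gamma$ acts continuously, the topological dual of
$\cC(W)$ is $\Hom_\Gamma(\cC,W')$, which computes $H^*(\Gamma,W')$.

\subsection{Construction of the transfer operator}

Let $\cR$ be the ring of germs along $\Lambda$ of smooth functions on $F$. A
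{\it kernel} is an $\cR$-linear, $\Gamma$-equivariant endomorphism $Q$ of
$\cR\otimes\cC$. Its entries lie in $\cR$ and vanish outside finitely many
$\Gamma$-orbits of pairs. If $W$ is an equivariant $\cR$-module, then $Q$ acts
on $\cC(W)$ by $(Qu)_\alpha=\sum_\beta Q(\alpha,\beta)u_\beta$.

We say that $Q$ {\it links $\beta$ to $\alpha$ at} $\xi\in\Lambda$ if
$\xi\in\supp Q(\alpha,\beta)$. We call $Q$ {\it contracting} if this always
implies $\|D_{y^{-1}\xi}(x^{-1}y)\|\le1/8$, where $x=x(\beta)$ and
$y=x(\alpha)$.

\begin{lem}\label{T}
There are kernels $T$ and $h$ of degrees $0$ and $1$ with
$1-T=[\partial,h]$, such that $T$ is contracting and
$B(\alpha,\xi)-B(\beta,\xi)\ge1$ whenever $T$ links $\beta$ to $\alpha$ at
$\xi$.
\end{lem}
\begin{proof}
Let $q$ be a large integer. The constants $R_0,R_1,\dots$ below do not depend
on $q$. Rays from $e$ to sufficiently close boundary points stay within a
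distance depending only on $\delta$ up to time $q$. Hence there are
$\phi_y\in\cR$, indexed by the $y$ with $|y|=q$, such that $\sum\phi_y=1$ and
$\dist(y,\gamma(q))\le R_0$ for every ray $\gamma$ from $e$ to a point of
$\Lambda\cap\supp\phi_y$. Put $\phi_{x,y}(\xi)=\phi_{x^{-1}y}(x^{-1}\xi)$.

Choose a linear chain contraction $\psi$ of the augmented complex $\cC$ and set
$\psi_y=y\psi y^{-1}$. For a vertex $x$, and inductively for an oriented
$p$-simplex $\beta$, define
$$Tx=\sum_y\phi_{x,y}\,y,\qquad
T\beta=\frac1{p+1}\sum_{x\in\beta}\sum_y\phi_{x,y}\,\psi_y(T\partial\beta).$$
Since $T\partial\beta$ is a cycle of the augmented complex, $T$ is an
equivariant chain map lifting the identity of $\cR$. Now $\cR\otimes\cC$ is a
projective resolution of $\cR$ over the crossed product $\cR\rtimes\Gamma$.
So $T$ is homotopic to $1$, which gives $h$.

We claim that if $T$ links a $p$-simplex $\beta$ to $\alpha$ at $\xi$, then
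$\alpha$ lies within a distance $R_p$ of $\gamma(q)$ for every ray $\gamma$
from $x(\beta)$ to $\xi$. For $p=0$ this holds by construction. Rays to $\xi$
which start at distance at most $d$ from each other stay uniformly close at
equal times. So, by induction, the germ of $T\partial\beta$ at $\xi$ and all
$y$ with $\xi\in\supp\phi_{x,y}$ are located within a bounded distance of
$\gamma(q)$. A ball contains only finitely many simplices. Hence $\psi_y$
maps chains supported in a ball of given radius about $y$ to chains supported
in a larger ball, whose radius is independent of $y$. This proves the claim.
For large $q$ the lemma now follows from (\ref{expand}).
\end{proof}

\subsection{The action on jets}

Let $E$ be the tensor product of $V^*$ with the density bundle of $F$. For
$0\le r\le\infty$ let $J^r$ be the quotient of $C^r(F,E)$ by the sections whose
derivatives of order at most $r$ vanish on $\Lambda$. For finite $r$ this is a
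Banach space. By Whitney's extension theorem \cite[Ch.~I]{Ma} we have
$J^\infty=\varprojlim J^r$. The dual of $J^\infty$ is the space of distribution
sections of $V$ supported in $\Lambda$ \cite[Thm.~2.3.3]{Ho}. We put
$\cJ^r=\cC(J^r)$.

Let $E_s$ be $E$ with the action multiplied by $e^{sb(g,\xi)}$. By
(\ref{cocycle}) the substitution $u_\alpha=e^{sB(\alpha,\cdot)}v_\alpha$
identifies chains with coefficients in jets of $E_s$ with $\cJ^r$. A kernel
$Q$ then becomes the entire family of operators $Q_s$ with entries
$e^{-s(B(\alpha,\cdot)-B(\beta,\cdot))}Q(\alpha,\beta)$. Explicitly,
\begin{equation}\label{transfer}
(Q_sv)_\alpha(\xi)=\sum_{\beta\in S_0}\sum_{g\in\Gamma}
Q_s(\alpha,g^{-1}\beta)(\xi)\ g^{-1}v_\beta(g\xi),\qquad\alpha\in S_0.
\end{equation}
If $Q$ is contracting, then $\|D_\xi g\|\le1/8$ at all $\xi\in\Lambda$ in the
support of the coefficient.

For $Q$ of degree zero we define the flat supertrace by the finite sum
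$$\Str^\flat Q_s=\sum_gw_s(g)\sum_{\alpha\in S_0}(-1)^{|\alpha|}
Q(\alpha,g^{-1}\alpha)(g_+),$$
where $g$ runs over the elements of infinite order. The terms with $g$ in a
given conjugacy class are indexed by the $\Gamma$-orbits in $[g]\times S$.
These correspond to the orbits in $S$ of the centralizer of $g$. Therefore
\begin{equation}\label{classes}
\begin{split}
\Str^\flat Q_s&=\sum_{[g]}\frac{w_s(g)}{n(g)}\,\tau_g(Q),\\
\tau_g(Q)&:=\sum_{\alpha\in\langle g\rangle\backslash S}(-1)^{|\alpha|}
Q(g\alpha,\alpha)(g_+).
\end{split}
\end{equation}

Let $\dot\partial=-[B,\partial]$ be the kernel with entries
$-(B(\alpha,\cdot)-B(\beta,\cdot))\partial(\alpha,\beta)$. Then
$\dot\partial_s=\frac d{ds}\partial_s$. By the chain rule we can fix $n_0$
such that $\dot\partial hT^{n_0}$ is contracting.

\section{Approximation and acyclicity lemmas}

\subsection{Approximation by operators of finite rank}

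Consider finitely many contracting kernels, and let $t_0>0$ be small. A
partition of unity splits each of the operators (\ref{transfer}) into finitely
many {\it elementary operators}
\begin{equation}\label{elem}
v_\beta\longmapsto a(\xi)\,g^{-1}v_\beta(g\xi),
\end{equation}
with values in some component $\alpha\in S_0$. Here $a$ depends on $s$, but
is supported in a fixed compact subset of a ball of radius $t_0$ about a point
$\xi_0\in\Lambda$. The map $g$ is $\frac14$-Lipschitz on the concentric closed
ball $U$ of radius $4t_0$.

\begin{lem}\label{approx}
Let $Q$ be a contracting kernel of degree zero and $\Omega\subset\C$ a disc.
\begin{enumerate}
\item There is $\nu\ge2$, independent of $r$, such that for all $r,n\ge1$ and
$s\in\Omega$ there is an operator $\Phi$ of degree zero on $\cJ^r$ which
vanishes on the kernel of $\cJ^r\to\cJ^{r-1}$ and satisfies
$$\rk\Phi\le C_r\nu^n,\qquad
\|Q_sT_s^n-\Phi\|+|\Str^\flat(Q_sT_s^n)-\Str\Phi|\le C_r\nu^n2^{-rn}.$$
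\item There is $s_0$, independent of $r$, such that for $\Ree s>s_0$ the
spectral radius of $T_s$ on $\cJ^r$ is less than one, and
$\sum_n2^n\Str^\flat(Q_sT_s^n)$ converges absolutely as a sum over $n$, $g$
and $\alpha$.
\end{enumerate}
\end{lem}
\begin{proof}
We first work on $(J^r)^{S_0}$. Expand $Q_sT_s^n$ into at most $C^{n+1}$
products of elementary operators with data $(a_i,g_i,U_i)$, $0\le i\le n$. A
product vanishes unless $g_i(\supp a_i)$ meets $\supp a_{i+1}$ for all $i<n$,
and in that case $g_iU_i\subset U_{i+1}$. So $g=g_n\cdots g_0$ is
$4^{-n-1}$-Lipschitz on $U_0$.

We use normal coordinates and trivializations of $E$ on the finitely many
balls and on their images. Induction on the order of the derivative shows that
the derivatives of $g_i\cdots g_0$ of orders $1,\dots,r$ are $O_r(2^{-i})$ on
$U_0$. The product has the form $v_\beta\mapsto\tilde a\cdot(v_\beta\circ g)$,
where $\tilde a$ is a product of $n+1$ matrix valued factors. At most $r$ of
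them are differentiated in a derivative of order $r$. Hence
$\|\tilde a\|_{C^r}\le C_rC^n$ for $s\in\Omega$, with $C$ independent of $r$.

By Lemma \ref{T} and for small $t_0$, the factors coming from $T$ are bounded
by $Ce^{-\Ree s/2}$ when $\Ree s\ge0$. Thus
$\|\tilde a\|_{C^r}\le C_{r,s}(Ce^{-\Ree s/2})^n$, again with $C$ independent
of $r$. This proves the second assertion.

Next we choose a point $\zeta\in\Lambda\cap gU_0$. If $gU_0$ meets
$\supp a_0$, then $gU_0\subset U_0$, and we let $\zeta$ be the fixed point of
$g$ in $U_0$. It is the limit of the iterates of the center of $U_0$, so it
lies in $\Lambda$. As $g$ contracts there, $g$ has infinite order and
$\zeta=g_+$. Otherwise we let $\zeta$ be the image of the center of $U_0$. In
this second case neither $\zeta$ nor any fixed point of $g$ lies in
$\supp a_0$.

In each product replace $v_\beta$ by its Taylor polynomial of degree $r-1$ at
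$\zeta$. This is well defined on $J^r$ since $\zeta\in\Lambda$. Let $\Phi$ be
the sum of the resulting operators. It has the required rank and vanishing
property. On $gU_0$ the $j$-th derivatives of the Taylor remainder are
$O_r(2^{-(r-j)n}\|v_\beta\|_{C^r})$. In the chain rule they are multiplied by
$j$ derivatives of $g$, each of which is $O_r(2^{-n})$. This gives the norm
estimate.

Only products which map a component $\alpha$ to itself contribute to either
supertrace. In the second case above both contributions vanish. In the first
case the induced map on Taylor polynomials is block triangular with respect to
the degree. Its trace is
$$\tr\tilde a(\zeta)\sum_{j<r}\tr S^j(D_\zeta g)
=\tr\tilde a(\zeta)\Big(\frac1{\det(1-D_\zeta g)}+O_r(2^{-rn})\Big).$$
We have $\tr(g^{-1}|E_{g_+})=\tr(g|V_{g_+})|\det D_{g_+}g|$ and
$B(\alpha,g_+)-B(g^{-1}\alpha,g_+)=\ell(g)$. So the main terms, taken with the
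signs $(-1)^{|\alpha|}$, add up to $\Str^\flat(Q_sT_s^n)$.

Finally we compress $\Phi$ to the direct summand $\cJ^r$. Since $Q_sT_s^n$
vanishes on the complement, this changes $\Str\Phi$ by
$O_r(\rk\Phi\cdot\|Q_sT_s^n-\Phi\|)$. We absorb this error by enlarging $\nu$.
\end{proof}

\subsection{$\Gamma$-acyclicity of flat germs}

Let $F_\C$ be a complexification of $F$. The bundle $E$ and the action of each
$g\in\Gamma$ extend holomorphically to a neighborhood of $F$, uniquely as
germs. Thus $\Gamma$ acts on the space $\cG^q$ of germs along $\Lambda$ of
smooth $E$-valued $(0,q)$-forms on $F_\C$. Let $\cN^q\subset\cG^q$ be the
submodule of germs which vanish to infinite order on $\Lambda$.

\begin{lem}\label{flat}
We have $H_p(\Gamma,\cN^q)=0$ for all $p,q\ge0$.
\end{lem}
\begin{proof}
Give $F_\C$ a Hermitian metric which restricts to the complexified metric
along $F$. The norms $\|D_\xi g\|$, $\xi\in\Lambda$, do not change. The
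construction of Lemma \ref{T}, with a partition of unity on $F_\C$, gives
kernels $T$ and $h$ acting on $\cC(\cN^q)$, with $1-T=[\partial,h]$ and $T$
contracting. Split $T$ into elementary operators (\ref{elem}).

Let $\Lambda_t$ be the $t$-neighborhood of $\Lambda$ in $F_\C$. For $t\le t_0$
each $g$ occurring in (\ref{elem}) maps $\supp a\cap\Lambda_t$ into
$\Lambda_{t/2}$. Therefore
$$\|T^nu\|_{C^j(\Lambda_t)}\le C_j^n\,\|u\|_{C^j(\Lambda_{2^{-n}t})}.$$
If $u$ is flat on $\Lambda$, the norm on the right is $O(2^{-nm})$ for every
$m$. So $\sum_nT^nu$ converges in $C^\infty(\Lambda_t)$ to a flat section, and
$1-T$ is bijective on $\cC(\cN^q)$. A bijective chain map induces a bijection
in homology. Since $1-T$ is homotopic to zero, the homology vanishes.
\end{proof}

\section{$\Gamma$-cohomology}

\subsection{Finite dimensionality}\label{findim}

Fix $\lambda$ and a disc $\Omega$ containing $\lambda$ and a real number
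greater than $s_0$. Let $\nu$ be as in Lemma \ref{approx} for both $Q=T$ and
$Q=\dot\partial hT^{n_0}$. Choose $r$ with $\nu2^{-r}<1/(4\nu)$. For
$s\in\Omega$ the essential spectral radius of $T_s$ on $\cJ^r$ is at most
$\nu2^{-r}$. By the analytic Fredholm theorem $(1-T_s)^{-1}$ is meromorphic on
$\Omega$.

Choose $\theta\in(1/(4\nu),1/(2\nu))$ such that the circle of radius $\theta$
misses the spectrum of $T_\lambda$. For $s$ near $\lambda$ let $\Pi_s$ be the
Riesz projection of $T_s$ for the part of the spectrum outside this circle. It
has finite rank, is holomorphic in $s$, commutes with $\partial_s$, and
satisfies
\begin{equation}\label{rest}
\|T_s^n(1-\Pi_s)\|\le C\theta^n.
\end{equation}

These objects do not change if we increase $r$. Indeed, for $r'\ge r$ the map
$\cJ^{r'+1}\to\cJ^{r'}$ commutes with $T_s$ and has dense range. By Lemma
\ref{approx} the spectral radius of $T_s$ on its kernel is less than $\theta$.
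So it is injective on each generalized eigenspace with eigenvalue of modulus at
least $\theta$. It maps this space onto the corresponding one in $\cJ^{r'}$,
because it intertwines the Riesz projections, which have finite rank. Hence
$\Pi_s$ and $(1-T_s)^{-1}(1-\Pi_s)$ are compatible holomorphic families on all
$\cJ^{r'}$. Their Taylor coefficients at $\lambda$ act continuously on
$\cJ^\infty$, and $\Pi_\lambda\cJ^\infty=\Pi_\lambda\cJ^r$.

The operator $U_s=\Pi_s\Pi_\lambda+(1-\Pi_s)(1-\Pi_\lambda)$ is invertible near
$\lambda$, and $U_s^{-1}\Pi_sU_s=\Pi_\lambda$. We obtain a finite complex of
finitely generated free $\cO$-modules
$$\cK=\big(\cO\otimes\Pi_\lambda\cJ^r,\ U_s^{-1}\partial_sU_s\big).$$
The meromorphic family $\kappa_s=h_s(1-T_s)^{-1}$ satisfies
$[\partial_s,\kappa_s]=1$. So $\cK$ becomes exact when $\ve$ is inverted. Since
$\cO$ is a discrete valuation ring, $\cK$ is a direct sum of complexes
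\begin{equation}\label{piece}
\cO\stackrel{\ve^m}{\longrightarrow}\cO\qquad\mbox{in degrees $p+1$ and $p$},
\qquad m\ge0.
\end{equation}
We define the $m_{p,j}$ to be the positive exponents occurring in degrees $p+1$
and $p$.

\begin{prop}\label{finite}
Formulas (\ref{plus}) and (\ref{dimk}) hold for $*=-\infty$.
\end{prop}
\begin{proof}
Let $E^k=E\otimes(\cO/\ve^k\cO)$, with the action multiplied by
$e^{(\lambda+\ve)b}$. The residue pairing shows that $W^k_{-\infty}$ is dual
to the space of $C^\infty$-jets of $E^k$ along $\Lambda$. The chain complex of
this jet space is $\cJ^\infty\otimes(\cO/\ve^k\cO)$ with differential
$\partial_{\lambda+\ve}$. The projection $\Pi_{\lambda+\ve}$ splits it into
$\cK/\ve^k\cK$ and a complex with the continuous contraction
$(1-\Pi)h(1-T)^{-1}(1-\Pi)$. Dualizing gives
$$H^*(\Gamma,W^k_{-\infty})\cong H^*\big(\Hom_\cO(\cK,\ve^{-k}\cO/\cO)\big),$$
compatibly with $\ve$ and with the inclusions for varying $k$.

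A summand (\ref{piece}) contributes the kernel of $\ve^m$ on $\ve^{-k}\cO/\cO$
in degree $p$ and its cokernel in degree $p+1$. Both have dimension
$\min\{k,m\}$. In the limit $k\to\infty$ the kernel becomes $\ve^{-m}\cO/\cO$
and the cokernel disappears. Cohomology commutes with this limit because $\cC$
is finitely generated and projective.
\end{proof}

\subsection{Distributions and hyperfunctions}

\begin{prop}\label{hyper}
The inclusion $W^k_{-\infty}\subset W^k_{-\omega}$ induces an isomorphism in
cohomology for $k=1,2,\dots$ and for $k=+$.
\end{prop}
\begin{proof}
It suffices to treat finite $k$. Replacing $V$ by $V^k$, we may assume $k=1$
and $\lambda=0$. Let $\cA$ be the space of germs along $\Lambda$ of analytic
sections of $E$. It is a DFS space (the strong dual of a Fr\'echet--Schwartz
space), and $\cA'=W^1_{-\omega}$ \cite[Ch.~IX]{Ho}. The inclusion in question
is the transpose of the jet map $\cA\to J^\infty$. We first show that this map
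is an isomorphism in homology.

By \cite{Gr} the set $\Lambda$ has a basis of Stein neighborhoods in $F_\C$.
Hence $(\cG^\bullet,\bar\partial)$ is a resolution of $\cA$. We claim that
$\cG^\bullet/\cN^\bullet$ is a resolution of $J^\infty$, where the kernel of
$\bar\partial$ in degree zero is identified with $J^\infty$ by restriction to
$F$. All these spaces are global sections of fine sheaves, so the claim is
local. Choose holomorphic coordinates $x+iy$ with $F=\{y=0\}$ and trivialize
$E$. By Borel's lemma the sheaf of smooth sections on $F_\C$ modulo those flat
on $\Lambda$ has the sections $J[[y]]$, where $J$ is the space of jets along
$\Lambda$ on the real coordinate patch. The automorphism
$\exp(i\sum y_j\partial_{x_j})$ of $J[[y]]$ conjugates
$\partial_{x_j}+i\partial_{y_j}$ to $i\partial_{y_j}$ and preserves the
constant term. So the claim is the formal Poincar\'e lemma in $y$.

By Lemma \ref{flat} the map of bounded double complexes
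$\cC(\cG^\bullet)\to\cC(\cG^\bullet/\cN^\bullet)$ is a quasi-isomorphism of the
total complexes. Since $\cC(\cdot)$ is exact, it follows that
$\cC(\cA)\to\cC(J^\infty)$ is a quasi-isomorphism.

By the proof of Proposition \ref{finite} both complexes thus have finite
dimensional homology. They consist of DFS spaces and of Fr\'echet spaces,
respectively. By the open mapping theorem their differentials have closed
range and are open onto it. By the Hahn--Banach theorem the cohomology of each
dual complex is then the dual of the homology. The proposition follows.
\end{proof}

\section{The singularities of the zeta function}

\subsection{The contribution of a conjugacy class}

\begin{prop}\label{local}
For every $g$ of infinite order only finitely many of the numbers
$\tau_g(\dot\partial hT^n)$ are non-zero. For all but finitely many conjugacy
classes $[g]$,
$$\sum_{n\ge0}\tau_g(\dot\partial hT^n)=\ell(g).$$
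\end{prop}
\begin{proof}
We evaluate all kernels and the function $B$ at $g_+$ and omit this point
from the notation. Then $B(g\alpha)=B(\alpha)+\ell(g)$.

{\it Step 1: a trace.} Let $\mathfrak A$ be the space of
$\langle g\rangle$-equivariant $S\times S$ matrices $Y$, alternating in both
indices, for which there is $C>0$ with
$$Y(\alpha,\beta)\ne0\ \Longrightarrow\
\dist(\alpha,\beta)\le C\,(B(\alpha)-B(\beta)+C).$$
Consider a non-zero term $Y(\alpha,\alpha')Y'(\alpha',\beta)$. We have
$B(\alpha')\le B(\alpha)+C$, so $\alpha'$ lies in a ball depending only on
$\alpha$ and $\beta$. Hence products are finite sums, and by the triangle
inequality $\mathfrak A$ is an algebra.

If $Y(g\alpha,\alpha)\ne0$ and $x=x(\alpha)$, then $|x^{-1}gx|$ is bounded. So
$x$ lies in finitely many cosets of the centralizer of $g$, and hence of
$\langle g\rangle$. The formula in (\ref{classes}) therefore defines $\tau_g$
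on all of $\mathfrak A$. The double sum for $\tau_g(YY')$ is finite as well,
and reindexing it shows that $\tau_g$ vanishes on graded commutators.

All kernels belong to $\mathfrak A$. By Lemma \ref{T},
$T^n(\alpha,\beta)\ne0$ implies $B(\alpha)-B(\beta)\ge n$ and
$\dist(\alpha,\beta)\le Cn$. This proves the first assertion. It also shows
that $\kappa=h\sum_{n\ge0}T^n$ belongs to $\mathfrak A$. We have
$[\partial,\kappa]=1$ and must compute $\tau_g(\dot\partial\kappa)$.

Let $\kappa'\in\mathfrak A$ be any other element of degree one with
$[\partial,\kappa']=1$. Then $\kappa-\kappa'=[\partial,\kappa'\kappa]$. Since
$[\partial,\dot\partial]=0$,
\begin{equation}\label{indep}
\tau_g(\dot\partial\kappa)-\tau_g(\dot\partial\kappa')
=-\tau_g([\partial,\dot\partial\kappa'\kappa])=0.
\end{equation}

{\it Step 2: a second contraction.} We may assume that $g$ is shortest in its
class and $|g|>8\delta$. Below, ``uniform'' means independent of $g$. Let
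$\cL\subset\cC$ be the subcomplex spanned by the vertices $z_i$ and the edges
$\mathsf e_i=[z_i,z_{i+1}]$ of the axis. Choose a
$\langle g\rangle$-equivariant nearest point projection
$\pr:\Gamma\to\{z_i\}$ and geodesics $I_x$ from $x$ to $\pr(x)$. The axis is a
uniform quasi-geodesic, so the following standard facts hold with uniform
constants.
\begin{itemize}
\item[(a)] The map $\pr$ is coarsely Lipschitz, and $\pr(I_x)$ is close to
$\pr(x)$.
\item[(b)] The segment $I_x$, followed by the axis in the positive direction,
stays close to a geodesic ray from $x$ to $g_+$.
\end{itemize}
Define $\pi:\cC\to\cL$ to be $\pr$ on vertices, to send an edge $[x,y]$ to the
path in the axis from $\pr(x)$ to $\pr(y)$, and to vanish in higher degrees.
This is a chain map which restricts to the identity on $\cL$.

There is a $\langle g\rangle$-equivariant $\eta$ with $[\partial,\eta]=1-\pi$
such that $\eta\beta$ is supported uniformly close to $I_{x(\beta)}$. We
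construct it by induction on the dimension, on representatives of the
$\langle g\rangle$-orbits of simplices, on which this group acts freely. Put
$x=x(\beta)$. By (a) and the induction hypothesis, the cycle
$\beta-\pi\beta-\eta\partial\beta$ of the augmented complex is supported within
a uniform distance $R$ of $I_x$. Geodesics from $\pr(x)$ to its vertices stay
within $R+\delta$ of $I_x$. By (R) the cycle bounds a chain $\eta\beta$ on
their union.

On $\cL$ define $\kappa_0z_i=-\sum_{j\ge i}\mathsf e_j$ and
$\kappa_0\mathsf e_i=0$. Then $[\partial,\kappa_0]=1$ on $\cL$. By (b) and
(\ref{expand}) the element $\kappa'=\eta+\kappa_0\pi$ belongs to
$\mathfrak A$, and $[\partial,\kappa']=1$.

{\it Step 3: evaluation.} Suppose that $(\dot\partial\eta)(g\alpha,\alpha)\ne0$
and let $x=x(\alpha)$. Then $gx$ is uniformly close to $I_x$. By (a),
$\pr(gx)=g\pr(x)$ is uniformly close to $\pr(x)$. These two points of the axis
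have distance $|g|$. So $\tau_g(\dot\partial\eta)=0$ as soon as $|g|$ exceeds a
uniform constant, which excludes only finitely many classes.

The operator $\dot\partial\kappa_0\pi$ vanishes in positive degrees, and its
image involves only the $z_i$. Put $\Delta_j=B(z_{j+1})-B(z_j)$. Then
$\dot\partial\mathsf e_j=-\frac12\Delta_j(z_j+z_{j+1})$. So the coefficient of
$gz_i=z_{i+|g|}$ in $\dot\partial\kappa_0z_i$ is
$\frac12(\Delta_{i+|g|-1}+\Delta_{i+|g|})$. Summing over $i$ modulo $|g|$ gives
$$\tau_g(\dot\partial\kappa_0\pi)=B(gz_0)-B(z_0)=\ell(g).$$
Together with (\ref{indep}) this proves the proposition.
\end{proof}

\subsection{Proof of the Patterson conjecture}

To complete the proof of Theorem \ref{general} it remains to continue $Z$ and
to prove (\ref{order}). Let $Q=\dot\partial hT^{n_0}$ and consider the power
series
$$f(s,t)=\sum_{n\ge1}t^n\Str^\flat(Q_sT_s^n).$$
For large $\Ree s$ we can put $t=1$ and rearrange, by Lemma \ref{approx}. Then
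(\ref{classes}) gives
$$f(s,1)=\sum_{[g]}\frac{w_s(g)}{n(g)}\sum_{n>n_0}\tau_g(\dot\partial hT^n).$$
For each fixed $n$ the number $\tau_g(\dot\partial hT^n)$ vanishes for all but
finitely many $[g]$. Moreover $Z'/Z=\sum_{[g]}\ell(g)w_s(g)/n(g)$, and each
$w_s(g)$ is entire. By Proposition \ref{local} we conclude that
\begin{equation}\label{entire}
f(s,1)-Z'(s)/Z(s)\quad\mbox{extends to an entire function.}
\end{equation}

Now let $\lambda$ be arbitrary and use the notation of Subsection
\ref{findim}. Let $\Phi$ approximate $Q_sT_s^n$ as in Lemma \ref{approx}. By
(\ref{rest}) the operator $\Phi(1-\Pi_s)$ has norm $O(\theta^n)$. Its rank is
$O(\nu^n)$, so its supertrace is $O(2^{-n})$. The numbers
$\Str^\flat(Q_sT_s^n)-\Str\Phi$ and $\Str((\Phi-Q_sT_s^n)\Pi_s)$ are
$O(\theta^n)$. Thus, uniformly for $s$ near $\lambda$,
$$\Str^\flat(Q_sT_s^n)=\Str(Q_sT_s^n\Pi_s)+O(2^{-n}).$$
It follows that $f(s,t)$ is the sum of
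$\Str\big(Q_s\,tT_s(1-tT_s)^{-1}\Pi_s\big)$ and a function which is holomorphic
for $s$ near $\lambda$ and $|t|<2$. For different $\lambda$ these expressions
agree on overlaps, by uniqueness of the continuation in $t$. Since $1-T_s$ is
invertible outside a discrete set, they define a meromorphic continuation of
$f(s,1)$ to $\C$.

By (\ref{entire}), $Z'/Z$ continues meromorphically, too. Since
$T_s^{n_0+1}(1-T_s)^{-1}-(1-T_s)^{-1}$ is entire, its polar part at $\lambda$
is that of
\begin{equation}\label{polar}
\Str(\dot\partial_s\kappa_s\Pi_s).
\end{equation}

Conjugate all operators by $U_s$. The derivative of the new differential
differs from the conjugate of $\dot\partial_s$ by $[\partial,Y]$, where
$Y=U_s^{-1}U_s'$ is holomorphic. Since $[\partial,\kappa]=1$ and $\partial$
commutes with $\Pi$, the term
$$\Str([\partial,Y]\kappa\Pi)=-\Str(Y\Pi)$$
is holomorphic. After the conjugation $\Pi$ is constant. So up to a holomorphic
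function (\ref{polar}) is the supertrace on $\cK$ of the derivative of the
differential composed with the meromorphic contraction $\Pi\kappa\Pi$.

By the argument of (\ref{indep}) this supertrace does not depend on the
contraction. By the computation just made, its polar part does not depend on
the $\cO$-basis of $\cK$. We may therefore evaluate it on the summands
(\ref{piece}), with the contraction $\ve^{-m}$. Such a summand contributes
$(-1)^pm/\ve$.

Hence $Z'/Z$ has at most a simple pole at $\lambda$, with the integer residue
$\sum(-1)^pm_{p,j}$. As $\lambda$ was arbitrary, $Z$ is meromorphic on $\C$ and
(\ref{order}) holds. Together with Propositions \ref{finite} and \ref{hyper}
this proves Theorem \ref{general}, and with it Theorem \ref{main}.
\hfill$\Box$

\section{Schottky groups with large $k(\lambda)$}

\subsection{A multiple zero in the limit}

For $l=(l_1,\dots,l_N)\in(0,\infty)^N$ and $\Ree\zeta>0$ put
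$$H(\zeta,l)=1-\sum_{j=1}^N\frac2{1+e^{\zeta l_j}},\qquad\zeta_0=1+i.$$

\begin{lem}\label{lengths}
For every $m\ge1$ there are $N\ge2$ and $l^0\in(0,\infty)^N$ such that the map
$l\mapsto(\partial_\zeta^jH(\zeta_0,l))_{0\le j<m}\in\C^m$ vanishes at $l^0$ and
is a submersion there.
\end{lem}
\begin{proof}
For $t>0$ let $v(t)\in\C^m$ be the vector of the derivatives of
$2/(1+e^{\zeta t})$ at $\zeta_0$ of orders $0,\dots,m-1$. As $t\to\infty$ its
$j$-th component is $2(-t)^je^{-t}(e^{-it}+o(1))$. Hence every non-zero real
linear form on $\C^m$ takes both signs on the curve $v$. This has two
consequences.

First, the convex cone generated by the curve is all of $\C^m$. So finitely
many of its points already generate this cone. Rounding coefficients, we see
that the additive semigroup $\Sigma$ generated by the curve meets every ball of
sufficiently large radius.

Second, the vectors $v'(t)$ span $\C^m$ over $\R$. So there is an open ball $O$
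each of whose points is a sum $v(t_1)+\dots+v(t_{2m})$ for which the $v'(t_j)$
form a real basis.

The $n$-fold sum $O+\dots+O$ is a ball with $n$ times the radius of $O$. For
large $n$ we therefore have $(1,0,\dots,0)\in\Sigma+O+\dots+O$. This writes
$(1,0,\dots,0)$ as a sum $\sum_jv(l_j^0)$ in which the $v'(l^0_j)$ span $\C^m$
over $\R$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

Let $N$ and $l^0$ be as in Lemma \ref{lengths}, and let $l$ vary in a small
neighborhood of $l^0$. For $a=\pm1,\dots,\pm N$ fix discs $D_a\subset\C$ with
real centers $p_a$ and disjoint closures, and put $l_{-a}=l_a$. Let
$g_a\in PSL(2,\R)$ have attracting fixed point $p_a$, repelling fixed point
$p_{-a}$ and translation length $tl_a$. For large $t$ the element $g_a$ maps
the complement of $D_{-a}$ into a compact subset of $D_a$. So $g_1,\dots,g_N$
freely generate a Schottky group $\Gamma$.

On the space of square integrable holomorphic functions on $\bigcup D_a$
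consider the trace class operator
$$(L_zu)(\xi)=\sum_{a\ne-a'}g_a'(\xi)^z\,u(g_a\xi),\qquad\xi\in D_{a'}.$$
The usual computation of its traces (see \cite{GLZ}) gives
$Z(s)=\det(1-L_{s+1/2})$.

As $t\to\infty$ we have $g_a\to p_a$ and $t^{-1}\log g_a'\to-l_a$ uniformly on
$D_{a'}$ for $a'\ne-a$. Expanding $u$ in powers of $\xi-p_a$, we see that
$L_{\zeta/t}$ converges in trace norm, locally uniformly in $(\zeta,l)$, to
$$(L^0_\zeta u)(\xi)=\sum_{a\ne-a'}x_a\,u(p_a),\qquad
x_a=e^{-\zeta l_a},\quad\xi\in D_{a'}.$$
The range of $L^0_\zeta$ consists of locally constant functions. On these,
$1-L^0_\zeta$ is the map
$$(u_a)_a\longmapsto\Big(u_a+x_au_{-a}-\sum_{a'}x_{a'}u_{a'}\Big)_a.$$
For $\Ree\zeta>0$ it is a rank one perturbation of the invertible map
$(u_a)\mapsto(u_a+x_au_{-a})$. Hence
$$\dim\ker(1-L^0_\zeta)\le1,\qquad
\det(1-L^0_\zeta)=H(\zeta,l)\prod_{j=1}^N(1-x_j^2).$$

The product does not vanish at $\zeta_0$. By Lemma \ref{lengths} the
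$(m-1)$-jet of $\det(1-L^0_\zeta)$ at $\zeta_0$, as a function of $l$, vanishes
at $l^0$ and is a submersion there. Restrict it to a $2m$-dimensional slice on
which it is a local diffeomorphism. By the Brouwer degree, every continuous
map which is uniformly close to it has a zero near $l^0$. So for large $t$ we
can choose $l$ such that $Z$ vanishes to order at least $m$ at
$\lambda=\zeta_0/t-1/2$. By upper semicontinuity we still have
$\dim\ker(1-L_{\zeta_0/t})\le1$.

An element of $H^0(\Gamma,W^1_{-\infty})$ is a distribution $\mu$ supported in
$\Lambda\subset\R$ with $\mu(u)=\mu((g')^{\lambda+1/2}\,u\circ g)$ for all
$g\in\Gamma$ and all $u$ which are smooth near $\Lambda$. Since
$\Lambda\cap D_a=g_a(\Lambda\setminus D_{-a})$, it satisfies
$\mu\circ L_{\zeta_0/t}=\mu$. It is determined by its values on functions which
are polynomial on each disc. As $1-L_{\zeta_0/t}$ has index zero, it follows
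that $\dim H^0(\Gamma,W^1_{-\infty})\le1$.

The group $\Gamma$ is free, so its cohomology vanishes in degrees $p\ge2$. By
(\ref{dimk}) there is no $m_{p,j}$ with $p\ge1$, and there is at most one
$m_{0,j}$. By (\ref{order}) there is exactly one, and it equals
$\ord_{s=\lambda}Z(s)$. Now (\ref{dimk}) gives
$$\dim H^0(\Gamma,W^k_*)=\dim H^1(\Gamma,W^k_*)=\min\{k,\ \ord_{s=\lambda}Z(s)\}.$$
This proves Theorem \ref{sharp}. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{BH} M.~Bridson and A.~Haefliger.
{\em Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{BLZ} R.~Bruggeman, J.~Lewis, and D.~Zagier.
Period functions for Maass wave forms and cohomology.
{\em Mem. Amer. Math. Soc.}, 237 (2015).

\bibitem{BO95} U.~Bunke and M.~Olbrich.
$\Gamma$-cohomology and the Selberg zeta function.
{\em J. reine angew. Math.}, 467 (1995), 199--219.

\bibitem{BO97} U.~Bunke and M.~Olbrich.
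Cohomological properties of the canonical globalizations of Harish-Chandra
modules. {\em Ann. Global Anal. Geom.}, 15 (1997).

\bibitem{BO98} U.~Bunke and M.~Olbrich.
Resolutions of distribution globalizations of Harish-Chandra modules and
cohomology. {\em J. reine angew. Math.}, 497 (1998).

\bibitem{BO99} U.~Bunke and M.~Olbrich.
Group cohomology and the singularities of the Selberg zeta function associated
to a Kleinian group. {\em Ann. of Math.}, 149 (1999), 627--689.

\bibitem{DR} N.~V.~Dang and G.~Rivi\`ere.
Topology of Pollicott--Ruelle resonant states. arXiv:1703.08037.

\bibitem{De} A.~Deitmar.
Selberg zeta functions for spaces of higher rank. arXiv:math/0209383.

\bibitem{DMS} B.~Delarue, D.~Monclair, and A.~Sanders.
Locally homogeneous Axiom A flows I: projective Anosov subgroups and
exponential mixing. arXiv:2403.14257.

\bibitem{DG} S.~Dyatlov and C.~Guillarmou.
Pollicott--Ruelle resonances for open systems.
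{\em Ann. Henri Poincar\'e}, 17 (2016).

\bibitem{Fr} D.~Fried.
The zeta functions of Ruelle and Selberg I.
{\em Ann. Sci. \'Ec. Norm. Sup.}, 19 (1986), 491--517.

\bibitem{Gr} H.~Grauert.
On Levi's problem and the imbedding of real-analytic manifolds.
{\em Ann. of Math.}, 68 (1958), 460--472.

\bibitem{GGHW} Y.~Guedes Bonthonneau, C.~Guillarmou, J.~Hilgert, and T.~Weich.
Ruelle--Taylor resonances of Anosov actions. arXiv:2007.14275.

\bibitem{GLW} Y.~Guedes Bonthonneau, T.~Lefeuvre, and T.~Weich.
The spectrum of Anosov representations. arXiv:2603.24519.

\bibitem{GLZ} L.~Guillop\'e, K.~Lin, and M.~Zworski.
The Selberg zeta function for convex co-compact Schottky groups.
{\em Comm. Math. Phys.}, 245 (2004), 149--176.

\bibitem{Ho} L.~H\"ormander.
{\em The Analysis of Linear Partial Differential Operators I}. Springer, 1983.

\bibitem{KLP} M.~Kapovich, B.~Leeb, and J.~Porti.
Anosov subgroups: dynamical and geometric characterizations.
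{\em Eur. J. Math.}, 3 (2017), 808--898.

\bibitem{LMPT} J.~Li, C.~Matheus, W.~Pan, and Z.~Tao.
Selberg, Ihara and Berkovich. arXiv:2412.20754.

\bibitem{Ma} B.~Malgrange.
{\em Ideals of Differentiable Functions}. Oxford University Press, 1966.

\bibitem{Ol} M.~Olbrich.
Cohomology of convex cocompact groups and invariant distributions on limit
sets. arXiv:math/0207301.

\bibitem{Pa} S.~J.~Patterson.
Two conjectures on Kleinian groups. Talk at Warwick, March 1993.

\bibitem{PP} S.~J.~Patterson and P.~Perry.
The divisor of Selberg's zeta function for Kleinian groups.
{\em Duke Math. J.}, 106 (2001), 321--390.

\bibitem{Ru} D.~Ruelle.
An extension of the theory of Fredholm determinants.
{\em Publ. Math. IH\'ES}, 72 (1990), 175--193.

\bibitem{We} T.~Weich.
Resonance chains and geometric limits on Schottky surfaces. arXiv:1403.7419.

\end{thebibliography}

\end{document}
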